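\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\allowdisplaybreaks[2]

\newcommand{\IB}{{\mathbb B}}
\newcommand{\IC}{{\mathbb C}}
\newcommand{\IF}{{\mathbb F}}
\newcommand{\IH}{{\mathbb H}}
\newcommand{\IM}{{\mathbb M}}
\newcommand{\IN}{{\mathbb N}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IQ}{{\mathbb Q}}
\newcommand{\IR}{{\mathbb R}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\tp}{{\mathsf T}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\im}{im}
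\DeclareMathOperator{\diag}{diag}
\newcommand{\ip}[1]{\mathopen{\langle}#1\mathclose{\rangle}}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Solidity of the von Neumann algebra of $\SL(3,\IZ)$]
{The group von Neumann algebra of $\SL(3,\IZ)$ is solid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the group von Neumann algebra of $\mathrm{SL}(3,{\mathbb Z})$
is solid, although this group is not biexact. Hence all of its non-amenable
subfactors are full and prime. More generally, a lattice in
$\mathrm{SL}(3,{\mathbb R})$ has a solid von Neumann algebra if and only if
it contains no copy of ${\mathbb Z}\times{\mathbb F}_2$.
The main new tool concerns non-singular actions of a group with a normal
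subgroup ${\mathbb R}^2$: if this subgroup acts conservatively and without
finite invariant measure, then there is an equivariant map into the
probability measures on the projective line.
\end{abstract}
\maketitle

\section{Introduction}
Recall that a finite von Neumann algebra $M$ is \emph{solid} (\cite{solid})
if the relative commutant of every diffuse von Neumann subalgebra of $M$ is
amenable. Every non-amenable subfactor of a solid factor is full and prime.
N.~Ozawa (\cite{solid}) proved that the group von Neumann algebra $L\Ga$ is
solid when $\Ga$ is exact and has the \emph{Akemann--Ostrand property}, which
means that the left-right representation of $\Ga\times\Ga$ on $\ell_2\Ga$ is
tempered modulo the compact operators. This covers all \emph{biexact} groups
(see \cite{bo}). The group $\SL(3,\IZ)$ is not biexact (\cite{sako}).
Nevertheless, Ozawa (\cite{full}) used the amenability of its centralizers to
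show that its strongly ergodic free actions give rise to full factors, as
C.~Houdayer and Y.~Isono (\cite{hi}) had shown for biexact groups.
This leaves the question whether $\SL(3,\IZ)$ also shares with biexact groups
their basic rigidity property, solidity. It is the critical case, because
$\SL(2,\IZ)$ is biexact, while $\SL(n,\IZ)$ contains $\IZ\times\IF_2$ for
$n\geq4$. In this paper, we prove that \emph{$L\SL(3,\IZ)$ is solid}
(Theorem~\ref{thm:main}). We also prove that \emph{for a lattice
$\Ga\le\SL(3,\IR)$, the algebra $L\Ga$ is solid if and only if $\Ga$ does not
contain $\IZ\times\IF_2$} (Corollary~\ref{cor:lattices}).

The closest earlier work is that of J.~Bassi and F.~R\u{a}dulescu (\cite{br})
on the Akemann--Ostrand property for $\SL(3,\IZ)$. They described the boundary
of the group by pairs of projective matrices, proved temperedness on several
parts of it (see also \cite{bip}), and obtained a mixing property on the rest.
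The Akemann--Ostrand property for $\SL(3,\IZ)$ is asserted in the earlier
preprint \cite{radulescu}, but \cite{br} and \cite{bassi} list it as an open
problem. We neither use it nor prove it. Non-biexact groups with solid
von Neumann algebras were constructed very recently in \cite{beyond} by other
methods. The classification of finite index bimodules between lattice factors
announced in \cite{oai} is not used here.

Our proof starts as in \cite{solid}. A Haar unitary $u\in L\Ga$ determines a
measure on the boundary of $\Ga$, and it suffices to show that an associated
representation of $\Ga\times\Ga$ is tempered. The difficult part of the
boundary is the space of rank two matrices up to scalars. It has the form
$(G\times G)/H$ with $G=\SL(3,\IR)$, and as in \cite[Section 3]{full} we pass
to the action of $H$ on $(\Ga\backslash G)^2$. The group $H$ has a normal
subgroup $N\cong\IR^2$. Where $N$ has a finite invariant measure, Ratner's
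theorem leads to Lebesgue measure, which is tempered. Where $N$ is conservative
without such a measure, the action is amenable by a general result,
Theorem~\ref{thm:plane}. The remaining dissipative case is dealt with by using
the powers of $u$. Two ingredients of Theorem~\ref{thm:plane} have well-known
ancestors. Directions of frequencies are used as in
\cite{burger,example,ioana}, and the search for a product structure at typical
scales is in the spirit of \cite{ek,hochman}.

\section{Actions of groups with a normal subgroup $\IR^2$}
In this section $H$ is a second countable locally compact group with a closed
normal subgroup $N\cong\IR^2$, and $H\acts(W,m)$ is a non-singular action on a
standard probability space. Conjugation on $N$ defines
$\theta\colon H\to\GL(2,\IR)$, and $H$ acts through $\theta$ on the space
$\IP^1$ of lines in $N$. Equivariance of a measurable map is meant almost
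everywhere, for each group element.

\begin{defn}
The action of $N$ is \emph{conservative} if
$\int_N\frac{d(vm)}{dm}(w)\,dv=\infty$ for a.e.\ $w$, and \emph{dissipative}
if this integral is finite for a.e.\ $w$. Both notions depend only on the
measure class.
\end{defn}

\begin{thm}\label{thm:plane}
Assume that the action of $N$ is conservative and that no $N$-invariant
probability measure is absolutely continuous with respect to $m$.
Then there is an $H$-equivariant measurable map $W\to\Prob(\IP^1)$.
\end{thm}

We fix some notation for the proof. Let $\cP$ be the convex set of probability
measures $\mu\ll m$. For a positive semidefinite $2\times2$ matrix $\Si$, let
$\gamma_\Si$ be the centered Gaussian measure on $N$ with covariance $\Si$, and
put $\mu_\Si=\gamma_\Si*\mu$. Scalars stand for scalar matrices.
The \emph{$(\mu,\Si)$-experiment} consists of independent random variables
$w\sim\mu$ and $T\sim\gamma_\Si$ and the output $w'=T\cdot w$, whose law is
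$\mu_\Si$. When $\Si$ is written as a sum, we split $T$ accordingly into
independent Gaussian variables. We fix a non-principal ultrafilter $\omega$ on
$\IN$ and put
\[
\Lim\varphi(s)=\lim_{n\to\omega}\frac1n\int_0^n\varphi(s)\,ds
\]
for bounded measurable $\varphi$. This mean is translation invariant.
We write $I(\,\cdot\,;\,\cdot\,)$ for mutual information and use its standard
properties (see \cite{gray}): the chain rule, Pinsker's inequality, and the
lower semicontinuity of relative entropy under weak convergence.

\begin{rem}\label{rem:basic}
The following facts will be used repeatedly.
\begin{enumerate}[(a)]
\item A bounded affine function on $\cP$ extends to a bounded linear functional
on $L^1(W)$, and so is given by integration against an element of $L^\infty(W)$.
\item If $\mu,\mu'\in\cP$ agree on the $N$-invariant sets, then
$\|\mu_{e^s\Si}-\mu'_{e^s\Si}\|\to0$ as $s\to\infty$, for every $\Si>0$.
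Indeed, by the Hahn--Banach theorem $\mu-\mu'$ is in the closed span of the
measures $v\nu-\nu$ with $v\in N$ and $\nu\in\cP$, and
$\|v\gamma_{e^s\Si}-\gamma_{e^s\Si}\|\to0$.
\item Let $\mu\mapsto\Psi_\mu$ be a bounded $H$-equivariant map from $\cP$ into
the positive measures on $\IP^1$. Suppose that $\Psi_\mu$ depends only on the
restriction of $\mu$ to the $N$-invariant sets, and that $\Psi_{Dm}$ is an affine
function of the $N$-invariant density $D$. Then $\Psi$ is affine on $\cP$.
By (a), one has $\Psi_\mu=\int\Psi_w\,d\mu(w)$ for an $H$-equivariant measurable
map $w\mapsto\Psi_w$.
\end{enumerate}
\end{rem}

Let $0<\Si\le\Si'$, and write $T=u+v$ in the $(\mu,\Si')$-experiment, where
$u\sim\gamma_\Si$ and $v\sim\gamma_{\Si'-\Si}$. Given $T$, the variables $v$ and
$w'$ are independent. Hence
\begin{equation}\label{eq:chain}
I(v;w')+I(v;T\mid w')=I(v;T)=\tfrac12\log\det(\Si'\Si^{-1}).
\end{equation}
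The quantity $I(v;w')$ is additive along chains $\Si\le\Si'\le\Si''$.
Indeed, for $T=u+v+v'$ one has
$I(v+v';w')=I(v';w')+I(v;w'\mid v')$, and the last term is $I(v;(u+v)\cdot w)$.
Thus there is a function $S_\mu$ on the positive definite matrices, unique up to
an additive constant, such that
\[
S_\mu(\Si')-S_\mu(\Si)=I(v;w').
\]
By \eqref{eq:chain}, one has $|S_\mu(\Si')-S_\mu(\Si)|\le\log t$ whenever
$t^{-1}\Si\le\Si'\le t\Si$.

Let $\IH$ be the hyperbolic plane of positive definite matrices up to scalars.
The group $H$ acts on it by $\Si\mapsto\theta(g)\Si\theta(g)^\tp$, and its
boundary is $\IP^1$.

\begin{lem}\label{lem:convex}
There are an $H$-invariant measurable function $\delta\colon W\to[0,1]$ and a
measurable family $(f_w)_{w\in W}$ of convex Lipschitz functions on $\IH$,
equivariant up to additive constants, with the following properties.
Put $\delta_\mu=\int\delta\,d\mu$ and $f_\mu=\int f_w\,d\mu(w)$ for $\mu\in\cP$.
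Then
\begin{equation}\label{eq:F}
\Lim\bigl(S_\mu(e^s\Si')-S_\mu(e^s\Si)\bigr)
=f_\mu(\Si')-f_\mu(\Si)+\tfrac12\delta_\mu\log\det(\Si'\Si^{-1}).
\end{equation}
If $A_1,A_2\geq0$ have rank one and $A_1+A_2$ is a multiple of $\Si$, then
\begin{equation}\label{eq:defect}
\Lim I(v_1;v_2\mid w')=f_\mu(\Si+A_1)+f_\mu(\Si+A_2)-2f_\mu(\Si),
\end{equation}
where $T=u+v_1+v_2$ in the $(\mu,e^s(\Si+A_1+A_2))$-experiment.
\end{lem}

\begin{proof}
Put $F_\mu(\Si)=\Lim(S_\mu(e^s\Si)-S_\mu(e^s))$ and
$\delta_\mu=\lim_{n\to\omega}S_\mu(e^n)/n\in[0,1]$. A telescoping argument gives
$F_\mu(t\Si)=F_\mu(\Si)+\delta_\mu\log t$. Therefore
\[
f_\mu(\Si):=F_\mu(\Si)-\tfrac12\delta_\mu\log\det\Si
\]
is a function on $\IH$ which satisfies \eqref{eq:F}. It is Lipschitz, uniformly
in $\mu$. For $g\in H$, the function
$S_{g\mu}(\theta(g)\Si\theta(g)^\tp)-S_\mu(\Si)$ is constant. Hence
$\delta_{g\mu}=\delta_\mu$, and $f_\mu$ is equivariant up to constants.

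By the chain rule and the independence of $v_1$ and $v_2$,
\begin{align*}
&\bigl(S_\mu(\Si+A_1)-S_\mu(\Si)\bigr)
 -\bigl(S_\mu(\Si+A_1+A_2)-S_\mu(\Si+A_2)\bigr)\\
&\qquad=I(v_1;w'\mid v_2)-I(v_1;w')=I(v_1;v_2\mid w').
\end{align*}
Multiplying the matrices by $e^s$ and using \eqref{eq:F}, we obtain
\eqref{eq:defect}, because the determinant terms cancel.
The point $\Si\in\IH$ is the midpoint of $\Si+A_1$ and $\Si+A_2$, and every
pair of distinct points of $\IH$ arises in this way. Thus $f_\mu$ is convex.

Next, let $\mu=t\mu_0+(1-t)\mu_1$, and sample $w$ by first choosing a random
label $\iota\in\{0,1\}$. Let $\ell(\Si)=I(\iota;w')\in[0,\log2]$ in the
$(\mu,\Si)$-experiment. For $\Si\le\Si'$ one has
\[
I(v;w'\mid\iota)-I(v;w')=I(v;\iota\mid w')=\ell(\Si)-\ell(\Si').
\]
Hence $\ell$ is decreasing and $tS_{\mu_0}+(1-t)S_{\mu_1}-S_\mu+\ell$ is
constant. As $s\to\infty$, the quantity $\ell(e^s\Si)$ converges to a limit
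which does not depend on $\Si$. It follows that $F_\mu(\Si)$ is affine in $\mu$,
and so are $\delta_\mu=F_\mu(e)$ and $f_\mu(\Si)$. Now
Remark~\ref{rem:basic}(a) provides $\delta$ and $f_w(\Si)$, first for $\Si$ in a
countable dense set and then by continuity. The Lipschitz and convexity
inequalities hold almost everywhere because they hold for every $\mu$.
\end{proof}

\begin{lem}\label{lem:frequency}
Assume that $\cP$ contains no $N$-invariant measure. Then there is an
$H$-equivariant measurable map $w\mapsto\Psi_w$ into the positive measures on
$\IP^1$ such that $\int\Psi_w\,d\mu(w)\neq0$ whenever $\delta_\mu<1$ and $f_\mu$
is constant on some non-empty open set.
\end{lem}

\begin{proof}
Let $\kappa$ be the Koopman representation of $H$ on $L^2(W)$. Let $\cK$ be the
Hilbert space obtained from the bounded continuous functions $\IR\to L^2(W)$ and
the semi-inner product $\Lim\ip{\xi(s),\xi'(s)}$. The shift
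$(V\xi)(s)=\xi(s+1)$ is unitary on $\cK$. Define $\xi_\mu(\Si)\in\cK$ by
\[
\xi_\mu(\Si)(s)=(d\mu_{e^s\Si}/dm)^{1/2},
\]
so that $V\xi_\mu(\Si)=\xi_\mu(e\Si)$. Let $\eta_\mu(\Si)$ be its projection
onto the $V$-invariant vectors.

We first show that $\eta_\mu(\Si)$ does not depend on $\Si$. Fix $\Si_0>0$.
By the mean ergodic theorem, $\eta:=\eta_\mu(\Si_0)$ is the limit of the
non-negative functions $\eta_n=n^{-1}\sum_{k=n+1}^{2n}\xi_\mu(e^k\Si_0)$.
Wide Gaussians are almost translation invariant, and so
$\sup_s\|\kappa(e^{s/2}v)\eta_n(s)-\eta_n(s)\|_2\to0$ for every $v\in N$.
Hence, for every $A\geq0$, convolution by $\gamma_{e^sA}$ changes the measure
$\eta_n(s)^2m$ by $o(1)$ in norm, uniformly in $s$. The Hellinger affinity of
two measures does not decrease when both are convolved by the same probability
measure. Therefore
\[
\ip{\xi_\mu(\Si),\eta}\le\ip{\xi_\mu(\Si+A),\eta}.
\]
On the other hand $\ip{\xi_\mu(e\Si),\eta}=\ip{\xi_\mu(\Si),\eta}$. Since any
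$\Si'>0$ lies between $e^{-k}\Si$ and $e^k\Si$ for some $k$, the number
$\ip{\eta_\mu(\Si),\eta_\mu(\Si_0)}=\ip{\xi_\mu(\Si),\eta}$ does not depend on
$\Si$. As $\Si_0$ was arbitrary, $\eta_\mu:=\eta_\mu(\Si)$ does not depend on
$\Si$ either. From
$\kappa(g)\xi_\mu(\Si)=\xi_{g\mu}(\theta(g)\Si\theta(g)^\tp)$ we get
$\kappa(g)\eta_\mu=\eta_{g\mu}$.

By assumption, $\kappa|_N$ has no non-zero invariant vector, and so its spectral
measure lives on $N^*\setminus\{0\}$. The map $\chi\mapsto\ker\chi$ thus yields
a $\kappa$-covariant representation $\varphi\mapsto\hat\varphi$ of $C(\IP^1)$ on
$L^2(W)$, which commutes with the $N$-invariant functions. We let it act
pointwise on $\cK$ and put
$\Psi_\mu(\varphi)=\ip{\hat\varphi\eta_\mu,\eta_\mu}$. This is equivariant and
continuous in $\mu$. By Remark~\ref{rem:basic}(b), it depends only on the
restriction of $\mu$ to the $N$-invariant sets. For a bounded $N$-invariant
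density $D$, one has $\eta_{Dm}=D^{1/2}\eta_m$ and
$\Psi_{Dm}(\varphi)=\ip{D\hat\varphi\eta_m,\eta_m}$. So
Remark~\ref{rem:basic}(c) gives the map $w\mapsto\Psi_w$.

It remains to show that $\eta_\mu\neq0$ if $\delta_\mu<1$ and $f_\mu$ is constant
near some point of $\IH$. We choose coordinates on $N$ so that this point is the
identity matrix. In the $(\mu,e^s)$-experiment, let $\pi_s$ be the conditional
law of $e^{-s/2}T$ given $w'$. This is a random element of $\Prob(N)$ with mean
$\gamma_1$. Hence the laws of the $\pi_s$ form a tight family, and applying
$\Lim$ to them gives a probability measure $P$ on $\Prob(N)$ with barycenter
$\gamma_1$.

Let $0<\alpha<1$ and write $T=u+v$ with $v\sim\gamma_{\alpha e^s}$. For
$\pi\in\Prob(N)$, let $\pi^\alpha$ be the law of $\alpha t+z$, where $t\sim\pi$
and $z\sim\gamma_{\alpha(1-\alpha)}$ are independent. Then the conditional law of
$e^{-s/2}v$ given $w'$ is $\pi_s^\alpha$. Fix $\alpha$ small, and let $v_1,v_2$
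be the components of $v$ in any orthonormal frame. By \eqref{eq:defect}, one has
$\Lim I(v_1;v_2\mid w')=0$. By lower semicontinuity, $\pi^\alpha$ is a product
measure in this frame for $P$-a.e.\ $\pi$. We apply this to two frames at an
angle of $45$ degrees. The Kac--Bernstein theorem (\cite[XV.8]{feller}) says that
independent variables whose sum and difference are independent are Gaussian with
equal variances. So $\pi^\alpha$ is Gaussian with scalar covariance. Dividing
characteristic functions, we see that $P$-a.e.\ $\pi$ is either a point mass or a
non-degenerate Gaussian measure.

Suppose that $\pi$ is almost surely a point mass. Its position then has law
$\gamma_1$. Since $I(v;w')$ is the expected relative entropy of $\pi_s^\alpha$
with respect to $\gamma_\alpha$, lower semicontinuity, \eqref{eq:chain} and
\eqref{eq:F} give
\[
\delta_\mu\log\frac1{1-\alpha}=\Lim I(v;w')\geq I(v;T)=\log\frac1{1-\alpha}.
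\]
This contradicts $\delta_\mu<1$. So $\pi$ is a non-degenerate Gaussian measure
with positive probability.

For $k\in\IN$, the function $\rho_k=d\gamma_{e^{-k}}/d\gamma_1$ is bounded and
continuous, and the density of $\mu_{e^{s-k}}$ with respect to $\mu_{e^s}$ at
$w'$ is $\int\rho_k\,d\pi_s$. Hence
\[
\ip{V^{-k}\xi_\mu(1),\xi_\mu(1)}=\int\Bigl(\int\rho_k\,d\pi\Bigr)^{1/2}dP(\pi).
\]
For a non-degenerate Gaussian measure $\pi$, one has
$\int\rho_k\,d\pi\to\frac{d\pi}{d\gamma_1}(0)>0$. By Fatou's lemma, the left
hand side has a positive lower limit as $k\to\infty$. Its Ces\`aro limit is
$\|\eta_\mu\|^2$, and so $\eta_\mu\neq0$.
\end{proof}

\begin{lem}\label{lem:partner}
If the action of $N$ is conservative and $\delta=1$ almost everywhere, then there
is an $H$-equivariant measurable map $W\to\Prob(\IP^1)$.
\end{lem}

\begin{proof}
In the $(\mu,\Si)$-experiment, let $T'$ be a second sample from the conditional
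law of $T$ given $w'$, conditionally independent of $T$. This conditional law has
a density, and so $T\neq T'$ almost surely. Let $\Theta(\mu,\Si)$ be the law of
the line spanned by $T-T'$. Note that the law of $(T,T',w')$ is a $3$-Lipschitz
function of the law of $(T,w')$ for the total variation norm. We will check that
$\Theta_\mu:=\Lim\Theta(\mu,e^s\Si)$ satisfies the hypotheses of
Remark~\ref{rem:basic}(c).

Let $\Si\le\Si'$ and write $T=u+v$ in the $(\mu,e^s\Si')$-experiment, with
$u\sim\gamma_{e^s\Si}$. By \eqref{eq:chain} and \eqref{eq:F},
\[
0\le\Lim I(v;T\mid w')=f_\mu(\Si)-f_\mu(\Si').
\]
Since $f_\mu$ is invariant under scalars, it follows that $f_\mu$ is constant
and that the middle term vanishes. By Pinsker's inequality, the expected total
variation distance between the conditional laws of $T$ given $w'$ and given
$(v,w')$ has $\Lim$ equal to zero. The second of these laws is the translate by
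$v$ of the conditional law of $u$ given $u\cdot w$. A translation does not affect
the difference of two samples. Hence $\Theta_\mu$ does not depend on $\Si$, and
therefore it is $H$-equivariant.

Next, assume that $\mu$ is equivalent to $m$. We claim that $|T-T'|\to\infty$ in
probability in the $(\mu,e^s)$-experiment as $s\to\infty$. Indeed, given $(T,w)$,
the variable $T'-T$ has a density proportional to
\[
v\longmapsto\exp\bigl(-\tfrac12e^{-s}(|T+v|^2-|T|^2)\bigr)\,\frac{d(v\mu)}{d\mu}(w).
\]
In probability, the first factor tends to $1$ uniformly on compact sets. The
second is locally integrable and has infinite integral, by conservativity.
This proves the claim.

Fix $a>0$. The $(\mu_a,e^s)$-experiment is obtained from the
$(\mu,e^s+a)$-experiment by subtracting from $T$ a Gaussian summand of covariance
$a$. This changes $T-T'$ by a variable which is bounded in probability.
Moreover $\|\gamma_{e^s+a}-\gamma_{e^s}\|\to0$. So the claim implies that
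$\Theta_{\mu_a}=\Theta_\mu$. By continuity this holds for all $\mu\in\cP$.
If $\mu$ and $\mu'$ agree on the $N$-invariant sets, then
$\|\Theta_\mu-\Theta_{\mu'}\|\le3\|\mu_a-\mu'_a\|\to0$ as $a\to\infty$, by
Remark~\ref{rem:basic}(b). Finally, replacing $m$ with $Dm$ for an $N$-invariant
density $D$ multiplies the law of $w'$ by $D$ and does not change the conditional
law of $T$ given $w'$. Thus $\Theta_{Dm}$ is affine in $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
It suffices to cover $W$ by finitely many invariant sets which admit equivariant
maps. Let $W_1$ be the invariant set of those $w$ for which $f_w$ is not constant
on any non-empty open set. In the Klein model of $\IH\cup\IP^1$, the intersection
of the closures of the sets $\{f_w\le c\}$, for $c>\inf f_w$, is non-empty,
compact and convex. For $w\in W_1$ it has no interior, and so it is a segment,
possibly a point. The average of the visual measures of its two endpoints gives
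an equivariant map on $W_1$. (The visual measure of a boundary point is the
point mass.)

On the set $W_2=\{w:\Psi_w\neq0\}$ we normalize $\Psi_w$. On the complement $W_3$
of $W_1\cup W_2$ one has $\delta=1$ almost everywhere. For otherwise there would
be a disc in $\IH$ and a non-null subset of $W_3$ on which $\delta<1$ and $f_w$ is
constant on that disc, and any $\mu\in\cP$ carried by this subset would
contradict Lemma~\ref{lem:frequency}. Hence Lemma~\ref{lem:partner} applies
to $W_3$.
\end{proof}

\section{Actions of lattices on matrices of rank two}
Let $G=\SL(3,\IR)$. We call a lattice $\Ga\le G$ \emph{admissible} if either
$\Ga=\SL(3,\IZ)$, or $\Ga$ is cocompact and the stabilizers in $\Ga$ of all lines
and planes in $\IR^3$ are amenable. In the second case, we agree that no line or
plane is rational. The transpose of an admissible lattice is admissible.
We fix an admissible $\Ga$ and put $\La=\Ga\times\Ga$.

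Let $Y$ be the manifold of real $3\times3$ matrices of rank two, up to non-zero
scalars. The group $G\times G$ acts transitively on $Y$ by
$(g_1,g_2)y=g_1yg_2^{-1}$. Let $\cF$ be the flag manifold of $\IR^3$. A line
$\ell\subset\im y$, or equivalently the plane $y^{-1}\ell\supset\ker y$,
determines equivariantly the pair of flags
\begin{equation}\label{eq:flags}
(\ell\subset\im y,\ \ker y\subset y^{-1}\ell)\in\cF\times\cF.
\end{equation}
Let $\nu$ be a finite measure on $Y$. We enumerate $\La=\{g_1=1,g_2,\ldots\}$ and
put $m=\sum_k2^{-k}g_k\nu$. This measure is quasi-invariant and satisfies
$\nu\le2m$. By an invariant set we mean a $\La$-invariant Borel set.

\begin{defn}
An invariant set $E\subset Y$ is \emph{flagged} if there is a $\La$-equivariant
measurable map $(E,m)\to\Prob(\cF\times\cF)$. For a Borel set $C\subset Y$ and
$h\in\Ga$, put
\[
C_h=\{y\in C:yh\in C\}\quad\mbox{and}\quad
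c_C(h)=\nu(C_h)^{1/2}\nu(C_{h^{-1}})^{1/2}.
\]
We say $\nu$ is \emph{right recurrent} if $\nu(C)^2\le\nu(E\setminus C)$ whenever
$E$ is invariant, $C\subset E$, and $c_C\in\ell_2\Ga$. \emph{Left recurrence} is
defined in the same way, with $hy$ in place of $yh$.
\end{defn}

Let $d$ be the usual metric on the projective plane $\IP^2$.

\begin{lem}\label{lem:energy}
Up to a null set, $Y$ is the union of a flagged set, the set where $\ker y$ is
rational, and an invariant set $Y_0$ with the following property. Let $\sigma$ be
the image of $m|_{Y_0}$ under $y\mapsto\ker y$. Then $\sigma$-a.e.\ $x\in\IP^2$
lies in no rational plane and satisfies
$\int d(x,x')^{-\ve}\,d\sigma(x')<\infty$ for some $\ve>0$.
\end{lem}

\begin{proof}
By \eqref{eq:flags}, we obtain a flagged set whenever we can choose equivariantly
a probability measure on the planes containing $x=\ker y$. If $x$ is not rational
but lies in a rational plane, this plane is unique, and we choose it. So we may
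remove all $x$ which lie in a rational plane. The remaining points have amenable
stabilizers. Indeed, for $\Ga=\SL(3,\IZ)$ the stabilizer acts faithfully on the
line $x$, because the fixed space of an integral matrix is rational. Thus each
stabilizer fixes a probability measure on the planes containing $x$, and we may
remove the countable invariant set of atoms.

Let $\sigma$ be the image of what is left of $m$. It is quasi-invariant and
non-atomic. Let $X_0$ be the set of $x$ such that
$\int d(x,x')^{-\ve}\,d\sigma(x')=\infty$ for all $\ve>0$. By the Besicovitch
differentiation theorem, $X_0$ is $\Ga$-invariant up to a null set. It suffices
to show that its preimage in $Y$ is flagged. For $x\in X_0$ and $\ve,r>0$, let
$\beta_x^{\ve,r}$ be the probability measure proportional to
\[
\max\{d(x,x'),r\}^{-\ve}\,d\sigma(x').
\]
It is a convex combination of normalized restrictions of $\sigma$ to balls
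centered at $x$. As $r\to0$, the total mass before normalization tends to
infinity, so the radii of these balls tend to zero in probability.
Let $h\in\Ga$ be $L$-bi-Lipschitz on $\IP^2$ and put $D=d(h\sigma)/d\sigma$.
Then $h\beta_x^{\ve,r}$ is proportional to $\beta_{hx}^{\ve,r}$ multiplied by $D$
and by a function with values in $[L^{-\ve},L^\ve]$. For a.e.\ $x\in X_0$, the
point $hx$ belongs to $X_0$ and is a Lebesgue point of $D$ with $D(hx)>0$. Hence
\[
\limsup_{r\to0}\|h\beta_x^{\ve,r}-\beta_{hx}^{\ve,r}\|\le2(L^{2\ve}-1).
\]
We push $\beta_x^{\ve,r}$ forward by the equivariant map which sends $x'$ to the
plane spanned by $x$ and $x'$. Taking weak$^*$ cluster points of the resulting
measure valued functions of $x$, first as $r\to0$ and then as $\ve\to0$, we
obtain an equivariant map on $X_0$.
\end{proof}

Let $p=\diag(1,1,0)$ and let $H\le G\times G$ be the stabilizer of its class in
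$Y$. Let $e_3$ be the third basis vector, which spans $\ker p$. The group
\[
N=\{g\in G:pg=p\}=\{1+e_3\otimes\phi:\phi\in(\IR^3/\IR e_3)^*\}
\]
is isomorphic to $\IR^2$, and we identify it with the normal subgroup
$\{1\}\times N$ of $H$. The lines in $N$ correspond $H$-equivariantly to the
planes $\ker\phi$ containing $\ker p$. We lift the class of $m$ to $G\times G$ by
using the Haar measure of $H$, and then push it down to
\[
W=(\Ga\backslash G)\times(\Ga\backslash G).
\]
This gives a non-singular action of $H$ on $W$ by right translations. As usual
(see \cite[Section 3]{full}), invariant subsets of $Y$ correspond to
$H$-invariant subsets of $W$. If such a subset of $W$ admits an $H$-equivariant
map $\beta$ into $\Prob(\IP^1)$, then the corresponding subset of $Y$ is flagged.
Indeed, view $\beta$ as having values in $\Prob(\cF\times\cF)$ by
\eqref{eq:flags}. Then $g\mapsto g\beta(\La g)$ is right $H$-invariant and
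$\La$-equivariant on the corresponding subset of $G\times G$.

\begin{lem}\label{lem:conservative}
If $\nu$ is right recurrent, then $N$ acts conservatively on the part of $W$
corresponding to $Y_0$.
\end{lem}

\begin{proof}
Since $N$ is normal, the dissipative part of its action is $H$-invariant.
Suppose that it contains the part corresponding to a non-null invariant set
$E\subset Y_0$. Then $\nu(E)>0$. Let $\tilde E$ be the set of matrices which
represent points of $E$, with the measure class given by $m$ and by Lebesgue
measure in the scalar direction. We first find an even measurable function $f>0$
on $\tilde E$ such that
\begin{equation}\label{eq:wander}
\sum_{h\in\Ga}f(yh)\le1\quad\mbox{for a.e.\ }y\in\tilde E.
\end{equation}
On the dissipative part of $W$, let $f_1>0$ be the reciprocal of the integral
over $N$ of the Radon--Nikodym derivatives. By Fubini's theorem,
$\int_Nf_1(wv)\,dv<\infty$ for a.e.\ $w$. Take a Borel function $\varphi>0$ on
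$G\times G$ whose $\La$-translates sum to $1$, and put
\[
f_2(gN)=\int_N\varphi(gv)f_1(\La gv)\,dv.
\]
Then $f_2>0$ is summable along almost every $\La$-orbit in the part of
$(G\times G)/N$ over $E$. The map
$(g_1,g_2N)\mapsto(g_1pg_2^{-1},g_1)$ identifies this part with
$\{(y,g_1)\in\tilde E\times G:g_1(\im p)=\im y\}$. By choosing a Borel section,
we identify it further with $\tilde E\times P_1$, where $P_1\le G$ is the
stabilizer of $\im p$. The measure class is the product class, and
$\{1\}\times\Ga$ acts on the first factor only. We restrict $f_2$ to a generic
point of $P_1$, divide it by its sum along the $\Ga$-orbit, and take the minimum
of the values at $\pm y$. This gives \eqref{eq:wander}.

Put $f_0([y])=\int_1^2f(ty)\,dt/t$ for $\|y\|=1$. For a.e.\ such $y$,
\begin{equation}\label{eq:count}
\sum_{h:\,1/2\le\|yh\|\le2}f_0([yh])
\le\int_{1/2}^4\sum_hf(tyh)\,\frac{dt}t\le\log8.
\end{equation}
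Choose a compact set $C\subset E$ with $\nu(C)^2>\nu(E\setminus C)$, and constants
$M,\ve>0$, such that on $C$ one has \eqref{eq:count}, $f_0\geq1/M$, and
$\int d(\ker y,x')^{-\ve}\,d\sigma(x')\le M$. In what follows, implicit constants
depend only on these choices. We note two consequences.
\begin{enumerate}[(i)]
\item For $y\in C$ and $t>0$, there are at most $M\log8$ elements $h\in\Ga$ with
$yh\in C$ and $t\le\|yh\|/\|y\|\le2t$. Indeed, if $h_0$ is one of them, apply
\eqref{eq:count} to $yh_0$.
\item For every ball $B\subset\IP^2$ of radius $r$, one has
$\nu(\{y\in C:\ker y\in B\})\lesssim r^\ve$.
\end{enumerate}

Let $a(h)$ be the middle singular value of $h$, so that $a(h^{-1})=a(h)^{-1}$.
Let $y\in C_h$. By compactness of $C$, the two non-zero singular values of $y$
are comparable, and so are those of $yh$. Hence $h^\tp$ multiplies the lengths of
all vectors in the plane $(\ker y)^\perp$ by factors comparable to
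$\|yh\|/\|y\|$. The minimax principle gives $a(h)\asymp\|yh\|/\|y\|$. By (i), it
follows that
\begin{equation}\label{eq:level}
\sum_{h:\,2^n\le a(h)\le2^{n+1}}\nu(C_h)\lesssim1\quad\mbox{for all }n\in\IZ.
\end{equation}
Let $v$ be a unit vector in $\ker y$. Since $\det h=1$, the length
$\|h^{-1}v\|$ is the factor by which $h^\tp$ multiplies areas in
$(\ker y)^\perp$. Thus $\|h^{-1}v\|\asymp a(h)^2$. Two singular values of
$h^{-1}$ are at least $a(h)^{-1}$. Therefore $v$ is within distance $O(a(h)^3)$ of
a line which depends only on $h$, namely a most contracted direction of $h^{-1}$.
By (ii), one has $\nu(C_h)\lesssim a(h)^{3\ve}$. Applying \eqref{eq:level} to
$h^{-1}$, we obtain
\[
\sum_{h\in\Ga}c_C(h)^2\le2\sum_{h:\,a(h)\le1}\nu(C_h)\nu(C_{h^{-1}})
\lesssim\sum_{n\geq0}2^{-3\ve n}<\infty.
\]
This contradicts right recurrence.
\end{proof}

\begin{lem}\label{lem:ratner}
Let $\mu$ be an $N$-invariant probability measure on $\Ga\backslash G$ such that
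$ge_3$ lies in no rational plane for $\mu$-a.e.\ $\Ga g$. Then $\mu$ is the
$G$-invariant probability measure.
\end{lem}

\begin{proof}
If $\Ga$ is cocompact, then the horospherical subgroup $N$ is uniquely ergodic on
$\Ga\backslash G$ (\cite{ep}). Let $\Ga=\SL(3,\IZ)$. We may assume that $\mu$ is
ergodic. By Ratner's theorem (\cite{ratner}), $\mu$ is the invariant probability
measure on a closed orbit $\Ga gS$ of a closed connected subgroup $S\supset N$.
We choose $g$ so that $ge_3$ lies in no rational plane. The group
$\Delta=\Ga\cap gSg^{-1}$ is a lattice in $gSg^{-1}$. By the Borel density
theorem, its Zariski closure contains every unipotent one-parameter subgroup of
$gSg^{-1}$. So the identity component $\mathbf S$ of this closure is a
$\IQ$-group which contains $gNg^{-1}$.

Every non-zero subspace invariant under $gNg^{-1}$ contains $ge_3$. Hence
$\mathbf S$ acts irreducibly on $\IQ^3$, and its unipotent radical is trivial.
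A reductive subgroup of $\SL(3)$ which contains a two-dimensional unipotent group
has semisimple rank two. Thus $\mathbf S=\SL(3)$. Since $\Delta$ normalizes the
Lie algebra of $gSg^{-1}$, the latter is an ideal, and $S=G$.
\end{proof}

\begin{thm}\label{thm:wall}
Let $\nu$ be a left and right recurrent finite measure on $Y$. Then, up to a null
set, $Y$ is the union of a flagged set, the set where $\ker y$ or $\im y$ is
rational, and an invariant set on which $m$ is absolutely continuous with respect
to Lebesgue measure.
\end{thm}

\begin{proof}
Consider the part of $W$ corresponding to $Y_0$. By Lemma~\ref{lem:conservative},
$N$ acts conservatively on it. Let $W_r$ be its largest subset which carries an
equivalent $N$-invariant probability measure $\mu$. The set $W_r$ is
$H$-invariant, and by Theorem~\ref{thm:plane} its complement corresponds to a
flagged subset of $Y_0$. The group $N$ acts only on the second coordinate of $W$,
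and $\ker(g_1pg_2^{-1})=\IR g_2e_3$. So Lemma~\ref{lem:ratner} applies to the
conditional measures of $\mu$ over the first coordinate. This shows that
$\mu=\mu_1\otimes\lambda$ for some $\mu_1$, where $\lambda$ is the $G$-invariant
probability measure on $\Ga\backslash G$.

Transposition exchanges the left and right sides. Thus, outside a flagged set and
the set where $\im y$ is rational, we likewise obtain an $H$-invariant set $W_l$
on which the measure class is that of $\lambda\otimes\mu_2$ for some $\mu_2$.
On $W_l\cap W_r$ the measure is absolutely continuous with respect to both
$\mu_1\otimes\lambda$ and $\lambda\otimes\mu_2$, and hence with respect to
$\lambda\otimes\lambda$. So $m$ is absolutely continuous on the corresponding
subset of $Y$.
\end{proof}

\section{Lattices with solid von Neumann algebras}
A unitary representation is said to be \emph{tempered} if it is weakly contained
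in the regular representation. We identify $L^2(L\Ga,\tau)$ with $\ell_2\Ga$ and
write $R_x$ for right multiplication by $x\in L\Ga$. We use the following
criterion of Ozawa (\cite[Lemma 5]{solid}). If $\Ga$ is exact and $Q\subset L\Ga$
is a von Neumann subalgebra such that the map
\begin{equation}\label{eq:Phi}
a\otimes R_x\longmapsto E_Q(a)R_x\in\IB(\ell_2\Ga)\qquad(a,x\in\IC\Ga)
\end{equation}
is continuous for the minimal tensor norm, then $Q$ is amenable. Here $E_Q$ is
the trace preserving conditional expectation. Discrete subgroups of $G$ are
exact, since they act topologically amenably on $\cF$ (see \cite[Chapter 5]{bo}).

\begin{thm}\label{thm:main}
The von Neumann algebra $L\Ga$ is solid for every admissible lattice $\Ga$.
In particular, $L\SL(3,\IZ)$ is solid, and all of its non-amenable subfactors are
full and prime.
\end{thm}

\begin{proof}
The last assertion follows from solidity by \cite[Proposition 2]{solid}.
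A diffuse subalgebra of $L\Ga$ contains a Haar unitary $u$, and it suffices to
show that $Q=\{u\}'\cap L\Ga$ is amenable. Define a state on $\IB(\ell_2\Ga)$ by
\[
\psi(T)=\lim_{n\to\omega}\frac1n\sum_{k=1}^n\ip{Tu^k,u^k}.
\]
It vanishes on the compact operators and is invariant under conjugation by $u$
and by $R_u$. By the mean ergodic theorem, $\psi(aR_x)=\tau(E_Q(a)x)$ for
$a,x\in L\Ga$. Let $(\cH,\zeta)$ be the GNS space and vector of $\psi$; we omit
the representation from the notation. The left-right action
$(s,t)g=sgt^{-1}$ of $\La$ on $\Ga$ gives a unitary representation $U$ of $\La$ on
$\cH$. The map \eqref{eq:Phi} is the compression of $a\otimes R_x\mapsto aR_x$ to
the closure of $\{R_x\zeta:x\in\IC\Ga\}$, which is a copy of $\ell_2\Ga$.
Hence it suffices to prove that $\zeta$ generates a tempered subrepresentation
of $U$.

The algebra $\ell_\infty\Ga=C(\beta\Ga)$ provides a $U$-covariant spectral measure
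$Z\mapsto1_Z$ on $\beta\Ga$. Let $\hat\nu$ be the distribution of $\zeta$. It is
carried by $\partial\Ga=\beta\Ga\setminus\Ga$. We call an invariant set
$Z\subset\partial\Ga$ \emph{tempered} if $1_Z\zeta$ generates a tempered
representation. Since $1_Z$ commutes with $U$, countable unions of tempered sets
are tempered. We will cover $\partial\Ga$ by tempered sets.

\medskip\noindent\emph{Step 1: a criterion.}
Suppose that there is an equivariant map $Z\to\Prob(\cF\times\cF)$, defined almost
everywhere for all translates of $\hat\nu$. Then $Z$ is tempered. Indeed,
$\La\acts\cF\times\cF$ is topologically amenable, and so by integration we get
measurable maps $\mu_i\colon Z\to\Prob(\La)$ which are asymptotically equivariant,
uniformly on $Z$. The coefficients of the vectors
\[
\sum_{g\in\La}\delta_g\otimes\mu_i(\,\cdot\,)(g)^{1/2}1_Z\zeta\in\ell_2\La\otimes\cH
\]
for the tensor product of the regular representation with $U$ converge to the
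coefficient of $1_Z\zeta$. By Fell's absorption principle, this tensor product is
a multiple of the regular representation.

\medskip\noindent\emph{Step 2: the pieces of the boundary.}
Following \cite{br}, extend the maps $g\mapsto[g]$ and $g\mapsto[g^{-1}]$ to
continuous maps $y$ and $y'$ from $\beta\Ga$ into the projective space of
$3\times3$ matrices. Since $\|g\|\|g^{-1}\|\to\infty$ as $g\to\infty$, one has
$yy'=y'y=0$ on $\partial\Ga$. So the pair of ranks of $(y,y')$ is $(1,1)$, $(2,1)$
or $(1,2)$. On the first piece, the map
\[
(\im y\subset\ker y',\ \im y'\subset\ker y)\in\cF\times\cF
\]
is equivariant, and this piece is tempered by Step 1. The other two pieces are
treated in the same way, with $y$ and $y'$ as well as left and right exchanged.
We therefore consider the piece where $y\in Y$. Let $\nu$ be the image on $Y$ of
the restriction of $\hat\nu$ to this piece. We use the same letter for a subset
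of $Y$ and for its preimage in $\partial\Ga$.

\medskip\noindent\emph{Step 3: the measure $\nu$ is left and right recurrent.}
Let $E\subset Y$ be invariant and $C\subset E$ be such that $c_C\in\ell_2\Ga$.
Put $\zeta_k=R_{u^k}\zeta$. By the invariance of $\psi$, this vector has the same
distribution $\hat\nu$ as $\zeta$. For $h\in\Ga$ one has
$1_CR_h1_C=1_{C_{h^{-1}}}R_h1_{C_h}$, and so
\[
|\ip{R_h1_C\zeta,1_C\zeta_k}|
\le\|1_{C_h}\zeta\|\,\|1_{C_{h^{-1}}}\zeta_k\|=c_C(h).
\]
Let $\ve>0$. By Kaplansky's density theorem, there is $b\in\IC\Ga$ with
$\|b\|\le1$ and $\|b-u^k\|_2<\ve$. Then $\|R_b\zeta-\zeta_k\|<\ve$. Since $1_E$
commutes with $R_b$, we obtain
\begin{align*}
\nu(C)=\ip{\zeta_k,1_C\zeta_k}
&\le|\ip{R_b1_E\zeta,1_C\zeta_k}|+\ve\\
&\le|\ip{R_b1_C\zeta,1_C\zeta_k}|+\nu(E\setminus C)^{1/2}+\ve\\
&\le\sum_{h\in\Ga}|u^k(h)|\,c_C(h)+\ve\|c_C\|_2+\nu(E\setminus C)^{1/2}+\ve.
\end{align*}
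The Fourier coefficients $u^k(h)$ tend to zero pointwise as $k\to\infty$ and are
bounded in $\ell_2\Ga$. Hence the sum tends to zero. As $\ve$ was arbitrary,
$\nu(C)^2\le\nu(E\setminus C)$. The proof of left recurrence is the same, with
$u^k\zeta$ in place of $\zeta_k$.

Thus Theorem~\ref{thm:wall} applies to $\nu$. The flagged set is tempered by
Step 1, and it remains to treat the two other sets.

\medskip\noindent\emph{Step 4: the rational set.}
Here $\Ga=\SL(3,\IZ)$. Suppose that $\ker y(z)$ is spanned by a non-zero vector
$v\in\IZ^3$. Let $\ell(z)\in\IP^2$ be the limit of $[gv]$ as $g\to z$ in
$\beta\Ga$. The map $\ell$ is Borel and satisfies $\ell((s,t)z)=s\ell(z)$.
Since $\|gv\|\geq1$, one has
\[
\frac{g^{-1}}{\|g^{-1}\|}\cdot\frac{gv}{\|gv\|}=\frac v{\|g^{-1}\|\|gv\|}\to0.
\]
Hence $\ell(z)\subset\ker y'(z)=\im y(z)$. By \eqref{eq:flags} and Step 1, the set
where $\ker y$ is rational is tempered. By transposition, so is the set where
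$\im y$ is rational.

\medskip\noindent\emph{Step 5: the absolutely continuous set.}
We first check that the quasi-regular representation $\kappa$ of $G\times G$ on
$L^2(Y)$ is tempered. Let $P_1$ and $P_2$ be the stabilizers in $G$ of $\im p$ and
$\ker p$. Then $H\le P_1\times P_2$ and $(P_1\times P_2)/H\cong\PGL(2,\IR)$.
The group $P_1\times P_2$ acts on this quotient by left and right translations,
through a homomorphism onto $\PGL(2,\IR)^2$ with amenable kernel. The left-right
representation of $\PGL(2,\IR)$ is tempered, because the reduced
$\mathrm C^*$-algebra of this group is nuclear. Hence
$L^2((P_1\times P_2)/H)$ is tempered for $P_1\times P_2$, and so is the induced
representation $\kappa$ for $G\times G$.

Let $K=\mathrm{SO}(3)^2$. By \cite[Theorem 2]{chh}, the coefficient of a
$K$-invariant vector of $\kappa$ is bounded by a multiple of the Harish-Chandra
function $\Xi$ of $G\times G$. This function lies in $L^{2+\ve}$ for every
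$\ve>0$, and it changes by a bounded factor under translations from a compact
set. Therefore $\Xi|_\La\in\ell_{2+\ve}\La$ for every $\ve>0$.

Fix a smooth $K$-invariant measure $dy$ on $Y$. Let $E$ be the set on which $m$ is
absolutely continuous. The vector $1_E\zeta$ is a limit of vectors $1_C\zeta$,
where $C\subset E$ is compact and $\nu|_C\le M\,dy$ for some $M$. By the
Cauchy--Schwarz inequality, the inner product of two vectors is bounded by the
Hellinger affinity of their distributions on $Y$. Thus
\[
|\ip{U_g1_C\zeta,1_C\zeta}|\le M\ip{\kappa(g)1_{KC},1_{KC}}\lesssim\Xi(g)
\]
for $g\in\La$. A positive definite function which belongs to $\ell_{2+\ve}\La$ for
every $\ve>0$ generates a tempered representation (\cite[Theorem 1]{chh}).
Hence $E$ is tempered, and the proof is complete.
\end{proof}

\begin{cor}\label{cor:lattices}
Let $\Ga$ be any lattice in $\SL(3,\IR)$. Then $L\Ga$ is solid if and only if
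$\Ga$ has no subgroup isomorphic to $\IZ\times\IF_2$.
\end{cor}

\begin{proof}
The condition is clearly necessary. By Margulis's arithmeticity theorem and the
classification of groups of type $A_2$ (see \cite{wm}), $\Ga$ is commensurable,
up to an automorphism of $G$, with the group of integral points of $\SL(1,D)$ or
$\SU(D)$. In the first case, $D$ is a central simple algebra of degree three over
$\IQ$. In the second, $D$ is a central simple algebra of degree three with an
involution of the second kind, whose center $F'$ is a quadratic extension of a
totally real field $F$, and the group is split at one real place of $F$ and compact
at the others. The algebra $D$ is either a matrix algebra or a division algebra.

If $D$ is a division algebra, then $\Ga$ is cocompact. Two non-commuting elements
of $D$ generate it over its center, and so they act irreducibly on $\IR^3$. Hence
the stabilizers of lines and planes are virtually abelian, and $\Ga$ is
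admissible.

If $D=\IM_3(\IQ)$, then $L\Ga$ embeds into $\IM_n(M)$ for some $n$, where
$M=L\SL(3,\IZ)$. The algebra $\IM_n(M)$ is solid. Indeed, a diffuse abelian
subalgebra contains a partition of unity into $n$ projections of trace $1/n$, and
the corresponding corners are isomorphic to $M$.

Finally, let $D=\IM_3(F')$, and diagonalize the hermitian form which defines the
involution. The integral points in the upper left $2\times2$ block form a lattice
in $\SL(2,\IR)$. They commute with $\diag(t,t,t^{-2})$ for every unit $t$ of $F'$
of norm one over $F$. By Dirichlet's unit theorem, some such $t$ has infinite
order. So $\Ga$ contains $\IZ\times\IF_2$ in this case.
\end{proof}

\begin{rem}
The last case in the proof includes cocompact lattices, namely those with
$F\neq\IQ$. Thus $\SL(3,\IR)$ has cocompact lattices with solid von Neumann
algebras and cocompact lattices with non-solid ones. In particular, solidity of
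$L\Ga$ is invariant neither under measure equivalence nor under quasi-isometry,
even among groups with property $\mathrm{(T)}$.
\end{rem}

\begin{rem}
The recurrence in Step 3 comes from the invariance of $\psi$ under $u$, and it is
needed for Lemma~\ref{lem:conservative}. It is not available for a general state
on the Calkin algebra. For this reason, our argument does not decide whether
$\SL(3,\IZ)$ has the Akemann--Ostrand property.
\end{rem}

\begin{thebibliography}{CHH}
\bibitem[Ba]{bassi} J. Bassi;
On inner-amenability and boundary actions.
Preprint. arXiv:2410.01447

\bibitem[BR]{br} J. Bassi and F. R\u{a}dulescu;
A mixing property for the action of $\SL(3,\IZ)\times\SL(3,\IZ)$ on the
Stone--\v{C}ech boundary of $\SL(3,\IZ)$.
arXiv:2111.13885

\bibitem[BIP]{bip} R. Boutonnet, A. Ioana, and J. Peterson;
Properly proximal groups and their von Neumann algebras.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er. (4)} \textbf{54} (2021), 445--482.

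\bibitem[BO]{bo} N. P. Brown and N. Ozawa;
\emph{$\mathrm C^*$-algebras and finite-dimensional approximations.}
Graduate Studies in Mathematics 88, Amer. Math. Soc., 2008.

\bibitem[Bu]{burger} M. Burger;
Kazhdan constants for $\SL(3,\IZ)$.
\emph{J. Reine Angew. Math.} \textbf{413} (1991), 36--67.

\bibitem[CHH]{chh} M. Cowling, U. Haagerup, and R. Howe;
Almost $L^2$ matrix coefficients.
\emph{J. Reine Angew. Math.} \textbf{387} (1988), 97--110.

\bibitem[EK]{ek} M. Einsiedler and A. Katok;
Invariant measures on $G/\Gamma$ for split simple Lie groups.
\emph{Comm. Pure Appl. Math.} \textbf{56} (2003), 1184--1221.

\bibitem[EP]{ep} R. Ellis and W. Perrizo;
Unique ergodicity of flows on homogeneous spaces.
\emph{Israel J. Math.} \textbf{29} (1978), 276--284.

\bibitem[Fe]{feller} W. Feller;
\emph{An introduction to probability theory and its applications, Vol. II.}
Second edition, Wiley, 1971.

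\bibitem[Gr]{gray} R. M. Gray;
\emph{Entropy and information theory.}
Second edition, Springer, 2011.

\bibitem[Ho]{hochman} M. Hochman;
Dynamics on fractals and fractal distributions.
Preprint. arXiv:1008.3731

\bibitem[HI]{hi} C. Houdayer and Y. Isono;
Bi-exact groups, strongly ergodic actions and group measure space
type $\mathrm{III}$ factors with no central sequence.
\emph{Comm. Math. Phys.} \textbf{348} (2016), 991--1015.

\bibitem[Io]{ioana} A. Ioana;
Relative property (T) for the subequivalence relations induced by the action of
$\SL_2(\IZ)$ on ${\mathbb T}^2$.
\emph{Adv. Math.} \textbf{224} (2010), 1589--1617.

\bibitem[OAI]{oai} OpenAI;
Arithmeticity of twisted finite correspondences for lattices over local fields.
Preprint, 2026. github.com/openai/math

\bibitem[Oz1]{solid} N. Ozawa;
Solid von Neumann algebras.
\emph{Acta Math.} \textbf{192} (2004), 111--117.

\bibitem[Oz2]{example} N. Ozawa;
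An example of a solid von Neumann algebra.
\emph{Hokkaido Math. J.} \textbf{38} (2009), 557--561.

\bibitem[Oz3]{full} N. Ozawa;
A remark on fullness of some group measure space von Neumann algebras.
\emph{Compos. Math.} \textbf{152} (2016), 2493--2502.

\bibitem[Rad]{radulescu} F. R\u{a}dulescu;
Unitary representations of the Roe algebra of a discrete group and symmetries.
Preprint. arXiv:1105.4854

\bibitem[Rat]{ratner} M. Ratner;
On Raghunathan's measure conjecture.
\emph{Ann. of Math. (2)} \textbf{134} (1991), 545--607.

\bibitem[Sa]{sako} H. Sako;
The class $S$ as an ME invariant.
\emph{Int. Math. Res. Not. IMRN} \textbf{2009}, 2749--2759.

\bibitem[Sol]{beyond}
Solid group von Neumann algebras beyond biexactness.
Preprint, 2026. arXiv:2612.15272

\bibitem[WM]{wm} D. Witte Morris;
\emph{Introduction to arithmetic groups.}
Deductive Press, 2015.
\end{thebibliography}
\end{document}
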